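\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dep}{depth}

\title{Nearly tight bounds for collaborative graph exploration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A team of $k$ agents starts at one vertex of an unknown undirected graph and has to visit every vertex. The agents move in synchronous rounds and share all information. On general graphs, no strategy with competitive ratio $o(k)$ was known. Even on trees, the optimal ratio was only known to lie between $\Omega(\log k/\log\log k)$ and $\OO(\log^2k)$. We show that the optimal deterministic competitive ratio on general graphs is $(\log k)^{3/2+o(1)}$.

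First, we give a strategy that explores every graph with $n$ vertices, all within distance $D$ of the start, in $\OO(\frac nk\log k+D\log^{3/2}k)$ rounds. It unfolds the graph online into a tree and explores this tree with a new synchronous algorithm. Second, we show that every deterministic strategy has competitive ratio $\Omega((\log k/\log\log k)^{3/2})$, already on trees.
\end{abstract}

\section{Introduction}

One agent can explore an unknown graph in linear time by depth-first search. Collaborative exploration, introduced by Fraigniaud et al.~\cite{FGKP}, asks how well this can be parallelized. The difficulty is that a team finds out where the work is only by doing it, and agents that were sent to the wrong place have to walk back.

We use the model of Dereniowski et al.~\cite{DDKPU} with global communication. There are $k\ge2$ deterministic agents, all starting at a vertex $r$ of a connected undirected graph $G$. Vertices have distinct names, and an agent that enters a vertex learns the names of its neighbors. In each round, every agent may cross one edge. Computation and communication are free, and nothing about $G$ is known in advance. The \emph{competitive ratio} of a strategy is the worst-case ratio between the number of rounds it takes to visit all vertices and the number that a team with a map would take.

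Let $n$ be the number of vertices and let $D$ be the \emph{radius}, that is, the largest distance of a vertex from $r$. A team with a map needs $\Theta(n/k+D)$ rounds. The lower bound is clear, and for the upper bound one cuts a tour around a breadth-first tree into $k$ equal parts.

Most earlier work concerns trees. Fraigniaud et al.~\cite{FGKP} achieved the ratio $\OO(k/\log k)$. After improvements by Cosson~\cite{C24} and by Cosson and Massouli\'e~\cite{CM24}, the latter authors~\cite{CM26} recently obtained a strategy that takes $2n/k+\OO(D\log^2k)$ rounds. This is optimal when an adversary schedules the moves~\cite{CM25}. For synchronous moves, the best lower bound on the competitive ratio is $\Omega(\log k/\log\log k)$. It is due to Dynia et al.~\cite{DLS}. Disser et al.~\cite{DMNSS} extended it to all $k\le n\log^cn$ and pointed to the wide gap between it and the known algorithms.

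Much less is known when the graph has cycles. Dereniowski et al.~\cite{DDKPU} obtained a constant ratio for very large teams, $k\ge Dn^{1+\varepsilon}$. Without such an assumption, it was open whether any strategy beats the ratio $\Theta(k)$ of a single depth-first search; see the discussion in~\cite{CM26}. Running a tree algorithm and ignoring the edges that close cycles does not give a bound, since the resulting spanning tree can be much deeper than $D$.

\subsection*{Our Results}

We determine the competitive ratio of collaborative graph exploration up to a factor of $\OO((\log\log k)^{3/2})$; see Table~\ref{tab}. Our main result is a strategy with ratio $\OO(\log^{3/2}k)$ on all graphs, which is also better than the previous bound for trees. We complement it with a lower bound showing that the exponent $3/2$ cannot be improved.

\begin{table}[h]
\centering
\begin{tabular}{lll}
 & lower bound & upper bound\\\hline
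trees, before & $\Omega(\log k/\log\log k)$ \cite{DLS,DMNSS} & $\OO(\log^2k)$ \cite{CM26}\\
graphs, before & $\Omega(\log k/\log\log k)$ \cite{DLS,DMNSS} & $\OO(k)$\\
graphs, this paper & $\Omega((\log k/\log\log k)^{3/2})$ & $\OO(\log^{3/2}k)$
\end{tabular}
\caption{Bounds on the optimal deterministic competitive ratio.\label{tab}}
\end{table}

The strategy has two independent parts. The first is a tree algorithm built on the power regularizer of Cosson and Massouli\'e~\cite{CM26}. Their analysis advances one leaf at a time. In the synchronous model we can advance almost all leaves at once, and the resulting cancellation saves a factor of $\sqrt{\log k}$. The second part presents an unknown graph to the tree algorithm as a tree with $\OO(n\log k)$ vertices, which only has to be explored to depth $3D$.

\subsection*{Further Related Work}

Teams on general graphs were also studied by Brass et al.~\cite{BCGX}. Ortolf and Schindelhauer~\cite{OS} obtained a ratio polylogarithmic in $n$ for grids with rectangular obstacles. For a single agent in a weighted graph, Balig\'acs et al.~\cite{BCZ} recently gave a constant-competitive strategy.

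Several of our tools have precedents. The device of tracking a team by a weighted tree with few leaves comes from the tree-mining game~\cite{C24,CM24}. Rounding with hysteresis is used in~\cite{CMbarely,CM26}. Taking a shortcut only when it gains a multiple of its length is the idea behind shallow-light trees~\cite{KRY}, and counting the scales at which a ball doubles is standard in metric embeddings~\cite{FRT}. Our lower bound hides the continuation of the tree in stars, as do Disser et al.~\cite{DMNSS}. It drives two recursive branches by a random walk, an idea that Bubeck et al.~\cite{BCR} used, in a different way, for the $k$-server problem.

\section{Results}

Logarithms are to base $2$ unless written $\ln$, and all implicit constants are absolute. Our main theorem is the following.

\begin{theorem}\label{thm:upper}
For every $k\ge2$ there is a deterministic strategy with $k$ agents that explores every graph with $n$ vertices and radius $D$ in
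\[ \OO\Big(\frac nk\log k+D\log^{3/2}k\Big) \]
rounds.
\end{theorem}

The second theorem shows that little room is left for improvement.

\begin{theorem}\label{thm:lower}
For all sufficiently large $k$ and every deterministic strategy with $k$ agents, there is a tree, with $n$ vertices and height $D$ say, on which the strategy needs
\[ \Omega\Big(\Big(\frac{\log k}{\log\log k}\Big)^{3/2}\Big(\frac nk+D\Big)\Big) \]
rounds.
\end{theorem}

Comparing both bounds with the offline optimum gives the following.

\begin{corollary}
The optimal competitive ratio of deterministic collaborative exploration is $\OO(\log^{3/2}k)$ and $\Omega((\log k/\log\log k)^{3/2})$, both on general graphs and on trees.
\end{corollary}

In another common model, the \emph{port model}, an agent sees only the name of its vertex, a numbering of the incident edges, and the number of the edge by which it arrived. The task is to traverse all $m$ edges, which takes $\Omega(m/k+D)$ rounds even with a map. The same competitive ratio can be achieved there.

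\begin{theorem}\label{thm:ports}
In the port model, $k\ge 2$ deterministic agents can traverse all edges of every graph with $m$ edges and radius $D$ in $\OO(\frac mk\log k+D\log^{3/2}k)$ rounds.
\end{theorem}

\section{Probing games}\label{sec:games}

The two parts of our strategy communicate through a variant of the exploration game of~\cite{DMNSS}. In this variant, the degree of a vertex need not be announced when the vertex is first visited.

A \emph{probing game} is played by an \emph{explorer} and a \emph{revealer} on a growing rooted tree $T$. Initially $T$ consists of its root, which we regard as created in round $0$, and all $k$ agents stand there. In each round $t\ge1$, the explorer lets each agent wait, move along an edge of $T$, or \emph{probe} the vertex on which it stands. The revealer answers the probes of a round one after the other. If it \emph{accepts} a probe, a new child is attached to the probed vertex and the agent moves to this child. If it \emph{refuses}, the agent may still move to the parent in the same round.

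A vertex at which a probe has been refused is \emph{exhausted}, and all later probes there must be refused. The explorer is \emph{eager} if every vertex is probed in the round after its creation.

Section~\ref{sec:explorer} gives an eager explorer that quickly exhausts all shallow vertices. Section~\ref{sec:unfold} gives a revealer that translates the moves of any eager explorer into moves on an unknown graph. Our strategy lets the two play against each other.

\section{Explorer construction}\label{sec:explorer}

\begin{lemma}\label{lem:explorer}
For every $k\ge2$ there is a deterministic eager explorer with the following property. If after $t$ rounds $T$ has $N$ vertices and some vertex of depth at most $d$ is not exhausted, then $t=\OO(N/k+(d+1)\log^{3/2}k)$.
\end{lemma}

Some agents will run depth-first searches. The others follow a flow on a slowly growing weighted tree, which directs them to the places where growth is held up.

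\begin{proof}
Let $M=\max\{4,\lceil\log(k+1)\rceil\}$ and $R=\lceil250M^{3/2}\rceil$, so that $(k+1)^{1/M}\le2$.

A \emph{skeleton} is a rooted tree with edge lengths $\ell_e>0$ in which the root has one child and every other inner node has two. The edges ending in leaves are called \emph{tips}. Put $L_e=\ell_e$ for a tip, and
\[ L_e=\ell_e+(L_f^{-M}+L_g^{-M})^{-1/M} \]
for an edge $e$ with child edges $f,g$. Define a flow $x$ by putting $x_e=1$ on the top edge and splitting $x_e$ between $f$ and $g$ in the ratio $L_f^{-M}:L_g^{-M}$. This is the unit flow minimizing $\sum_e\ell_ex_e^{1+1/M}$, the regularizer of~\cite{CM26}.

Let $a_e=\ell_ex_e^{1/M}$ and $h_e=L_ex_e^{1/M}$. Then $h_e=a_e$ for tips, and $h_f=h_g=h_e-a_e$ otherwise. Write $\Phi$ for the value of $L_e=h_e$ at the top edge. It equals the sum of the $a_e$ along any root-to-leaf path, so it is at most the length of any such path. We call a set of edges an \emph{antichain} if none of them lies below another.

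\begin{claim}\label{cl:growth}
Suppose that every tip $z$ grows at rate $\dot\ell_z=V_zx_z^{-1/M}$ with $V_z\in[0,1]$, and that all other lengths are constant. Then:
\begin{enumerate}[(a)]
\item $\dot\Phi=\sum_zx_zV_z$;
\item $\dot h_e\ge0$ for all $e$, and $\dot x_z\ge0$ for every tip with $V_z=0$;
\item if $E$ is a union of at most $k$ root-to-leaf paths, then $\sum_{e\in E}\ell_e|\dot x_e|\le4M^{3/2}$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $U_e=x_e^{-1}\sum_zx_zV_z$, summed over the tips equal to or below $e$. For an edge $e$ with children $f,g$ we have $\dot L_e=(x_f/x_e)^{1+1/M}\dot L_f+(x_g/x_e)^{1+1/M}\dot L_g$. By induction, $U_e=x_e^{1/M}\dot L_e$ for all $e$, which gives (a). It also gives $\dot L_f/L_f=U_f/h_f$, and differentiating the splitting rule yields
\begin{equation}\label{eq:split}
\frac{\dot x_f}{x_f}-\frac{\dot x_e}{x_e}=M\,\frac{U_e-U_f}{h_f}.
\end{equation}
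From $\dot h_e=U_e+h_e\dot x_e/(Mx_e)$ and \eqref{eq:split} we obtain $\dot h_f=(1-h_f/h_e)U_e+(h_f/h_e)\dot h_e$. Thus $\dot h\ge0$ by induction from the top. If $V_z=0$, then $\dot x_z$ has the sign of $\dot h_z$. This proves (b).

For (c), let $E_f$ be the set of edges of $E$ equal to or below $f$. For each $u$, the edges $e\in E_f$ with $h_e-a_e<u\le h_e$ form an antichain. So there are at most $k$ of them, and their total flow is at most $x_f$. Using concavity and integrating over $u\in(0,h_f]$,
\[ \sum_{e\in E_f}\ell_ex_e=\sum_{e\in E_f}a_ex_e^{1-1/M}\le h_fk^{1/M}x_f^{1-1/M}\le2h_fx_f^{1-1/M}. \]
In the following sums, $f$ is not the top edge, $f^+$ is its parent, and $q_f=x_f/x_{f^+}$. Summing \eqref{eq:split} along root paths and applying Cauchy--Schwarz, we get
\[ \sum_{e\in E}\ell_e|\dot x_e|\le2M\sum_{f\in E}x_f^{1-1/M}|U_f-U_{f^+}|\le2M\sqrt{\Sigma_1\Sigma_2}, \]
where
\[ \Sigma_1=\sum_f\frac{x_f(U_f-U_{f^+})^2}{1-q_f},\qquad \Sigma_2=\sum_{f\in E}x_f^{1-2/M}(1-q_f). \]
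Each of two siblings $f,g$ with parent $e$ contributes
\[ x_eq_fq_g(U_f-U_g)^2=x_fU_f^2+x_gU_g^2-x_eU_e^2 \]
to $\Sigma_1$. The sum telescopes to twice the variance of $V$ under $x$, so $\Sigma_1\le1/2$.

The term of $f$ in $\Sigma_2$ is at most $\int_{x_f}^{x_{f^+}}x_fu^{-1-2/M}\,du$. The edges $f\in E$ with $x_f\le u<x_{f^+}$ form an antichain, so their total flow is at most $\min\{1,ku\}$. Hence
\[ \Sigma_2\le\int_0^1\min\{1,ku\}\,u^{-1-2/M}\,du\le k^{2/M}(2+\ln k)\le6M, \]
and (c) follows.
\end{proof}

We now describe the explorer. Each agent is either \emph{free} or an \emph{owner}, and each agent has a \emph{post}, which is a vertex of $T$. Each owner also has a \emph{base} in $T$. The explorer maintains a skeleton whose tips are \emph{live} or \emph{dead}, with one live tip for each owner.

We view the edges of $T$ as unit segments. Each live tip has a \emph{position} in $T$, which is either the base of its owner or a point of the edge entering that base. In the first case the tip is \emph{blocked}. When a live tip grows, its position moves towards the base at the same speed, and we say that this skeleton edge \emph{covers} the part of $T$ that is traversed.

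Initially all posts are at the root, one agent is an owner with the root as its base, and the skeleton is a blocked tip of length $1/2$. A round consists of four steps.
\begin{enumerate}
\item Every owner probes. If it is refused and is not at its base, it moves to the parent. A free agent that is not at its post moves towards it. A free agent at its post probes if a blocked tip is positioned there, and waits otherwise.
\item Every free agent whose probe at a vertex $v$ was accepted becomes an owner, with the new vertex as its base. For each such agent we \emph{fork} the blocked tip at $v$ by attaching two short new tips to it. Both are positioned at $v$; one belongs to the old owner and one to the new owner.

Then consider each owner whose base is exhausted. If it stands on its base, it becomes free and its tip dies. Otherwise its base moves one edge towards it.
\item The skeleton grows for time $1/R$ as in Claim~\ref{cl:growth}. Blocked tips have $V_z=0$, other live tips have $V_z=x_z^{1/M}$ (unit speed), and dead tips have $V_z=1$.
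\item The posts are updated as described below.
\end{enumerate}

By induction, after each round the paths from the bases down to their owners are disjoint and consist of exactly the vertices that are not exhausted. An agent that creates a vertex is an owner in the next round, so the explorer is eager. Since $R$ is an integer, tips reach their bases exactly at the end of a round. Lengths stay finite in Step~3, because a dead tip has $\dot\ell_z=\ell_z/h_z$ and $h_z$ does not decrease.

Let $E$ be the union of the root paths of the live tips. A vertex becomes a base at most once, so each edge of $T$ is covered by at most one skeleton edge. If $e\in E$ covers a fraction $\theta$ of the edge entering $v$, put $X_v=\theta x_e$. Put $X_v=1$ for the root and $X_v=0$ in all other cases. Flow conservation gives
\begin{equation}\label{eq:excess}
X_v-\sum_{c\text{ child of }v}X_c\ \ge\ \begin{cases}x_z&\text{if a blocked tip $z$ is positioned at $v$,}\\0&\text{otherwise.}\end{cases}
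\end{equation}
In the $i$-th fork, we give the new tips length at most $2^{-i-1}$, and so small that the values $X_v$ change by at most $2^{-i}$ in total. This is possible by continuity.

Let $Y_v$ be the number of posts in the subtree of $v$. In Step~4, for every $v$ other than the root, we replace $Y_v$ by the closest element of $\{\lfloor kX_v\rfloor-1,\lfloor kX_v\rfloor\}$. The posts are then moved to realize the new values with least total distance, which is $\sum_v|\Delta Y_v|$.

\begin{claim}\label{cl:posts}
The new values can be realized, and they put at least $kx_z-2$ posts at the position of each blocked tip $z$. In the first $t$ rounds the posts move a total distance $P\le N+2k+kt/25$.
\end{claim}

\begin{proof}
The values stay nonnegative, and we have to check that $Y_v\ge\sum_cY_c$. For the root this follows from \eqref{eq:excess}. For another vertex, if no child value has increased, then $\sum_cY_c$ is at most both the old $Y_v$ and $\lfloor kX_v\rfloor$, hence at most the new $Y_v$. If some $Y_c$ has increased, it now equals $\lfloor kX_c\rfloor-1$, and so $\sum_cY_c\le\lfloor kX_v\rfloor-1\le Y_v$. The bound for blocked tips follows from \eqref{eq:excess}, as $kX-2\le Y\le kX$.

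The quantity $|kX_v-Y_v-1|$ starts at $1$, and each update decreases it by $|\Delta Y_v|$. So $P$ is at most $N$ plus $k$ times the total variation of the $X_v$. This variation is at most twice the total increase. Deaths of tips cause no increase, and forks cause at most $1$. By Claim~\ref{cl:growth}(c), Step~3 causes at most $(4M^{3/2}+1)/R\le1/50$ per round.
\end{proof}

Call an agent \emph{busy} in a round if it probes or moves. We count busy rounds, summed over the agents. There are at most $N$ accepted probes and at most $N$ refused probes of owners. Free agents therefore make $W\le P+2N$ steps towards their posts. A base is never exhausted at the start of a round, so an agent must change its vertex between any two probes that it makes as a free agent and that are refused. There are thus at most $k+2N+W$ such probes. The total is at most
\[ 4N+2W+k\le10N+5k+2kt/25. \]

Let $\beta_\tau$ be the flow, at the end of round $\tau$, on the tips that were blocked during Step~3 of that round. Suppose there are $b$ such tips. In round $\tau+1$ their $b$ owners are busy, and so are the at least $k\beta_\tau-2b$ agents posted at them. So at least $k\beta_\tau/3$ agents are busy, and
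\[ \sum_{\tau<t}\beta_\tau\le30N/k+15+6t/25. \]

By Claim~\ref{cl:growth}(b), the blocked flow is at most $\beta_\tau$ throughout Step~3. In Claim~\ref{cl:growth}(a), an unblocked live tip contributes $x_z^{1+1/M}$, and the dead tips contribute their total flow. Treating the dead tips as one term and using convexity,
\[ \dot\Phi\ge(k+1)^{-1/M}(1-\beta_\tau)^{1+1/M}\ge(1-2\beta_\tau)/2. \]
Forks do not decrease $\Phi$. After $t$ rounds we therefore have $2R\Phi\ge t/2-60N/k-31$.

Finally, some base has depth at most $d$. The root path of the corresponding tip has length at most $d+1$, so $\Phi\le d+1$. The lemma follows.
\end{proof}

\section{Unfolding construction}\label{sec:unfold}

\begin{lemma}\label{lem:unfold}
Given any deterministic eager explorer, $k$ agents on an unknown graph $G$ with $n$ vertices and radius $D$ can simulate a probing game against it, round for round, such that
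\begin{enumerate}[(i)]
\item $T$ never has more than $\OO(n\log k)$ vertices, and
\item as long as $G$ has an unvisited vertex, some vertex of $T$ of depth at most $3D$ is not exhausted.
\end{enumerate}
\end{lemma}

The tree $T$ will consist of two kinds of paths. \emph{Ticket paths} re-enter known territory whenever a worthwhile shortcut is found, and this gives (ii). \emph{Work paths} keep exploring at total cost $\OO(n)$. For (i), we charge $\OO(\log k)$ steps of ticket paths to each step of a work path.

\begin{proof}
Every vertex of $T$ has a \emph{location} in $G$. The root is located at $r$, and adjacent vertices have equal or adjacent locations. An agent at a vertex of $T$ physically stands at its location.

The revealer marks certain visited vertices as \emph{processed}, starting with $r$ in round $0$, and ignores all other visits. The \emph{known graph} consists of the edges with a processed endpoint, and its unprocessed vertices form the \emph{frontier}. We write $d$ for the current distance in the known graph and $d_t$ for this distance at the end of round $t$. These distances never increase.

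Let $F$ be the tree rooted at $r$ in which the parent of each known vertex is its first processed neighbor. Frontier vertices are leaves of $F$. We write $d_F$ and $\dep$ for distance and depth in $F$, and $u\wedge v$ for the lowest common ancestor. Note that $d\le d_F$ on known vertices.

\paragraph{Groups.}
The frontier is partitioned into \emph{groups}, each with a distinguished member called its \emph{target}. After round $0$ there is one group, with an arbitrary target. For a member $u$ of a group with target $z$, let $\gap(u)=d_F(u,u\wedge z)$. Thus $\gap(u)=0$ exactly if $u=z$. Groups change by two operations.
\begin{itemize}
\item \emph{Processing} a target $z$ replaces it in its group by its children in $F$. If the group is now empty, it disappears. Otherwise its new target is a member $z'$ minimizing $3\dep(z')+d_F(z,z')$.
\item \emph{Splitting} at a member $u$ other than the target $z$ takes the child $c$ of $u\wedge z$ towards $u$. The members in the subtree of $c$ form a new group, whose target $z'$ is a member of least depth. The old group keeps $z$.
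\end{itemize}
In both cases we speak of a \emph{jump} to $z'$ of \emph{length} $d_F(z,z')$.

\begin{claim}\label{cl:groups}
The following hold.
\begin{enumerate}[(a)]
\item Every frontier vertex $u$ is within $F$-distance $3\gap(u)$ of the target of its group.
\item The gap of a frontier vertex can decrease from a value $g$ only through a jump of length at least $g/3$ to the new target of its group.
\item The jumps have total length $\OO(n)$.
\end{enumerate}
\end{claim}

\begin{proof}
By the triangle inequality, a target $z$ satisfies $3\dep(z)\le3\dep(u)+d_F(z,u)$ for all members $u$ of its group. This means that $d_F(z,u\wedge z)\le2d_F(u,u\wedge z)$, which gives (a). Only targets are replaced by their children, so by induction any two members $u,v$ of a group satisfy
\begin{equation}\label{eq:balance}
d_F(u,u\wedge v)\le3\,d_F(v,u\wedge v).
\end{equation}
If a jump from $z$ to $z'$ decreases the gap of $u$, then the path from $z$ to $z'$ contains $u\wedge z$. Now (b) follows from \eqref{eq:balance}.

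For (c), consider a group $Q$ with target $z$, and let $S(Q)$ be the number of edges of the smallest subtree of $F$ containing $Q$. Give the group the potential
\[ 3\big(\dep(z)-\min_{u\in Q}\dep(u)\big)+10S(Q). \]
Splitting does not increase the total potential. If a processed target has $j\ge1$ children, compare $z'$ with a child: the jump length plus the change in potential is at most $4+10j$.

If it has no children and the group survives, choose another member $v$ with $z\wedge v$ deepest, and let $g=d_F(z,z\wedge v)$. Then $S(Q)$ drops by at least $g$. Comparing $z'$ with $v$ and using \eqref{eq:balance} gives $d_F(z,z')+3(\dep(z')-\dep(z))\le4g+6g$. So the jumps caused by processing have total length at most $14n$.

For each vertex $b$ of $F$, at most one group at a time meets the subtrees of two different children of $b$. Once this group loses one of these subtrees, it never regains it. So each vertex $c$ is split off at most once. Let $H(c)$ be one plus the final height of the subtree of $c$. By \eqref{eq:balance}, the jump that splits off $c$ has length at most $4\min\{H(c),H(c')\}$ for some sibling $c'$. Fix a tallest child of every vertex. These jumps then have total length at most $8\sum H(c)$, summed over all other children $c$. This is at most $8n$, because following tallest children from these $c$ gives disjoint paths with $H(c)$ vertices.
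\end{proof}

\paragraph{Tickets.}
A \emph{ticket} has a location in $G$, a \emph{label} and a \emph{length}. It is \emph{pending} from the moment it is issued until it is \emph{cancelled} or \emph{redeemed}. To redeem a ticket with location $x$ and label $\lambda$, we remove it from the pending tickets and go through the frontier vertices $y$ in any order. Let $L=d(x,y)$. If some pending ticket with location $y'$ and label $\lambda'$ satisfies
\begin{equation}\label{eq:covered}
\lambda'+3d(y',y)\le\lambda+3L,
\end{equation}
we do nothing. Otherwise we cancel all pending tickets located within distance $L/3$ of $y$, and issue a \emph{child} ticket with location $y$, length $L$ and label $\lambda+L$. We also fix a shortest known path from $x$ to $y$ as its \emph{route}.

The first ticket has location $r$, label $0$ and length $0$, and is redeemed in round $0$. A ticket is \emph{live} if it or one of its descendants is pending. A ticket that has stopped being live never becomes live again.

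\paragraph{The revealer.}
Each group has a \emph{work path} in $T$. That of the first group starts at the root. To \emph{extend} a work path, we attach a child to its last vertex. The child is located one step closer to the target in the known graph, or at the target if the path is already there.

Each ticket has a \emph{ticket path}, which is extended by following the route and is \emph{complete} when the route ends. The path of the first ticket is just the root. The path of any other ticket starts at the last vertex of its parent's path, once that is complete. So a complete path ends at a depth equal to the label.

Let $\varepsilon=2^{-14}$. A probe at a vertex $w$ of $T$ is answered by the first rule that applies.
\begin{enumerate}
\item If $w$ is the last vertex of the work path of a group, extend this path.
\item If $w$ is the last vertex of the incomplete path of a live ticket, choose one such ticket. Let $y$ be its location and $\ell$ the number of missing edges. If $y$ is on the frontier and $\gap(y)>\varepsilon\ell$, then split at $y$, start the work path of the new group at $w$, and extend it. Otherwise extend the ticket path.
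\item Refuse.
\end{enumerate}
At the end of each round, we first process every current target on which an agent stands, at most one per group. Then we redeem, one after the other, the pending tickets whose location is processed and which were issued at least $\varepsilon L$ rounds ago, where $L$ is the length of the ticket.

When a ticket path is completed, the location of the ticket is processed or is a target, and at least $L$ rounds have passed since the ticket was issued. So the ticket is no longer pending at the end of that round. In particular, all its children exist before the last vertex of its path is first probed. It follows that a refusal is never followed by an acceptance at the same vertex, so the revealer obeys the rules of the game.

\begin{claim}\label{cl:depth}
Statement (ii) holds.
\end{claim}

\begin{proof}
Let $v$ be unprocessed, and let $d_G$ be the distance in $G$. We show that after each round some pending ticket, with location $x$ and label $\lambda$, satisfies $\lambda+3d_G(x,v)\le3D$. The first ticket satisfies this inequality.

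Suppose such a ticket is redeemed. Let $y$ be the first unprocessed vertex on a shortest path from $x$ to $v$ in $G$. Then $y$ is on the frontier and $d(x,y)=d_G(x,y)$. So the ticket in \eqref{eq:covered}, or else the new ticket at $y$, satisfies the inequality.

Suppose next that a ticket with location $y'$ and label $\lambda'$ is cancelled by a new ticket with location $y$ and label $\lambda+L$. As \eqref{eq:covered} fails and $d(y',y)\le L/3$, we have $\lambda'>\lambda+L+3d(y',y)$. So the new ticket inherits the inequality.

There is thus a pending ticket with label at most $3D$, and its path is incomplete. Among this ticket and its ancestors, take the earliest one with an incomplete path. Rule~2 has applied to the last vertex of that path ever since the vertex could first be probed. So this vertex is not exhausted.
\end{proof}

To prove (i), we fix any number of rounds and consider only these. For later $t$, we let $d_t$ be the distance at the end of the last round considered.

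\begin{claim}\label{cl:work}
The work paths have total length $\OO(n)$. The number of groups in a round is at most $k$, and its sum over all rounds is $\OO(n)$.
\end{claim}

\begin{proof}
An extension either decreases the distance to the target or is followed by processing the target. This distance increases only through jumps, by at most their length. A work path started by Rule~2 begins within distance $\ell+2\gap(y)=\OO(\gap(y))$ of its target, where the gap is taken before the split. By Claim~\ref{cl:groups}(b), this is at most a constant times the length of the jump. Claim~\ref{cl:groups}(c) now gives the first statement.

The explorer is eager, so every group extends its work path in every round in which it exists. At most $k$ probes are accepted per round. This gives the second statement.
\end{proof}

\begin{claim}\label{cl:tickets}
The ticket paths have total length $\OO(n\log k)$.
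\end{claim}

\begin{proof}
Call a ticket \emph{used} if it is redeemed or its path has an edge.

First consider used tickets of length less than $2^{10}$. At most $n$ of them are the last ticket issued at their location. Any other one was cancelled while its location $y$ was on the frontier. Its path was therefore extended in a round in which it was pending and $y$ was a target. Only one ticket per location is pending at a time, so by Claim~\ref{cl:work} there are $\OO(n)$ such tickets.

From now on we consider only used tickets of length $L\ge2^{10}$. The \emph{scale} of such a ticket is the power of two $s$ with $s\le L<2s$, and we write $\rho=2^{-10}s$. Its \emph{cost} is $\min\{L,j/\varepsilon\}$, where $j$ is the number of rounds during which it is pending. A redeemed ticket has cost $L$. The path of any other ticket grows only while the ticket is pending, by at most one edge per round. So it suffices to bound the total cost $C$. We need three observations.

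\medskip\noindent\emph{Bundles.} A \emph{bundle} is a set of tickets of scale $s$, any two of which are located within distance $12\rho$ when the later one is issued. Since $12\rho\le s/3$, no two of them are pending at the same time. Hence the tickets of a bundle that are pending at some point of a given interval of $\OO(\rho)$ rounds have total cost $\OO(s)$. Indeed, all but the first and the last are pending only within the interval.

\medskip\noindent\emph{Doubling.} Consider the targets at the end of round $\tau$. For one of them, $z$, let $B(z,u)$ be the set of those targets $z'$ with $d_{\tau+u}(z,z')\le u$. This set grows with $u$ and has between $1$ and $k$ elements. Call $(z,\tau)$ \emph{doubling} at scale $s$ if $|B(z,8s)|\ge2|B(z,\rho)|$. As $8s=2^{13}\rho$, each pair is doubling at no more than $13\log k$ scales. Moreover, if neither $(z,\tau)$ nor $(z',\tau)$ is doubling at scale $s$, then
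\begin{equation}\label{eq:doubling}
d_{\tau+2\rho}(z,z')\le7s\quad\Longrightarrow\quad d_{\tau+\rho}(z,z')\le2\rho.
\end{equation}
Otherwise $B(z,\rho)$ and $B(z',\rho)$ would be disjoint subsets of both $B(z,8s)$ and $B(z',8s)$, and the smaller one would double.

\medskip\noindent\emph{Attendance.} Take a ticket issued at the end of round $t$, with location $y$, whose parent has location $x$. Its \emph{window} consists of the $\rho$ rounds $\tau$ with $t-2\rho<\tau\le t-\rho$. These are positive, since $L\le2(t+1)$. Let $y_\tau$ be the ancestor of $y$ in $F$, possibly $y$ itself, that is on the frontier at the end of round $\tau$. A vertex is processed in a later round than its parent, so $d_F(y,y_\tau)\le2\rho$.

We say that $y$ is \emph{attended} at $\tau$ if $\gap(y_\tau)\le\rho$ at the end of round $\tau$. In this case the target $z$ of the group of $y_\tau$ \emph{attends} $y$, and $d_F(y,z)\le5\rho$ by Claim~\ref{cl:groups}(a).

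Suppose instead that $y$ is not attended. Since the ticket is used, $y$ is processed or has gap at most $\varepsilon L\le\rho$ at some moment while the ticket is pending. So the gap of $y_\tau$ drops to at most $\rho$ after round $\tau$ and no later than this moment. By Claim~\ref{cl:groups}, this happens through a jump of length at least $\rho/3$ to a vertex within $F$-distance $5\rho$ of $y$. We call it the \emph{arrival} at $y$.

Call the ticket \emph{minor} if its parent has length $L'>8L$. If it is not minor, then $x$ was processed fewer than $\varepsilon L'\le8\varepsilon L<\rho$ rounds before round $t$, and hence after round $\tau$. The same definitions then apply to $x$. If $x$ is not attended, the arrival at $x$ takes place in one of the rounds $\tau+1,\dots,t$.

\medskip
We divide the cost of each ticket into $\rho$ equal shares, one for each $\tau$ in its window, and charge each share according to the first case that applies.
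\begin{enumerate}[(A)]
\item If $y$ is not attended, charge the arrival at $y$.
\item If $y$ is attended by $z$ and $(z,\tau)$ is doubling, charge $(z,\tau)$.
\item If the ticket is minor, charge its parent.
\item If $x$ is not attended, charge the arrival at $x$.
\item Otherwise $x$ is attended by some $z^*$, and we charge $(z^*,\tau)$.
\end{enumerate}
In case (E), the pair $(z^*,\tau)$ is doubling. If it were not, then $d_t(z^*,z)\le L+10\rho$ and \eqref{eq:doubling} would give $L=d_t(x,y)\le12\rho$, which is false.

Fix a scale $s$. The tickets that charge a given jump in case (A) form a bundle. Each of them is pending at some point between the jump and $2\rho$ rounds later. So the jump receives $\OO(s)$. The tickets that charge a given pair $(z,\tau)$ in case (B) also form a bundle and are issued within $2\rho$ rounds. So the pair receives $\OO(s/\rho)=\OO(1)$.

For the other cases, fix $\tau$ as well, and take two tickets that charge the same object in the same case. Their parents are located within $F$-distance $10\rho$ of each other. Their own locations are attended by targets $z,z'$ that are not doubling, and
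\[ d_{\tau+2\rho}(z,z')\le4s+20\rho\le7s. \]
By \eqref{eq:doubling}, the two tickets are located within distance $12\rho$ when the later one is issued. So these tickets again form a bundle, and the object receives $\OO(1)$ for this $\tau$. In case (D), a given jump is charged for at most $2\rho$ values of $\tau$, so it receives $\OO(s)$.

In case (C), the members of the bundle are issued by the same redemption, so each would cancel the previous one before it could be used. The bundle thus has at most one member. Summing over the $\rho$ values of $\tau$, the parent receives at most $2s$.

We now sum over the scales. A jump is charged only at scales where $\rho$ is at most three times its length. By Claim~\ref{cl:groups}(c), the jumps receive $\OO(n)$ in total. By Claim~\ref{cl:work} there are $\OO(n)$ pairs $(z,\tau)$, and each receives $\OO(\log k)$. A parent of length $L'$ has cost $L'$ and receives at most $\sum_{s<L'/8}2s\le L'/2$. Altogether $C\le C/2+\OO(n\log k)$, as required.
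\end{proof}

Claims~\ref{cl:work} and~\ref{cl:tickets} give (i).
\end{proof}

\section{Lower bound construction}\label{sec:lower}

\begin{lemma}\label{lem:lower}
Let $p\ge2$, $m\ge10^5p^2\ln p$ and $k\ge p^32^m$ be integers, and put $R=p^3$ and $L=3R$. For every deterministic strategy with $k$ agents there is a tree of height at most $2L^m$ with at most $5kL^m$ vertices that the strategy has not explored after $RL^m$ rounds.
\end{lemma}

At each of $m$ nested levels, the tree has two branches, and the demand for agents shifts between them like a random walk. Agents that follow the demand spend time in transit, and agents that do not follow it are in the wrong place. Either way the team loses a factor of $1-\Omega(p^{-2})$ per level.

\begin{proof}
We build a random tree while the strategy runs. Children are attached to a vertex only before its neighbors are revealed. Vertices of depth greater than $2L^m$ are hidden from the agents and deleted at the end. Each outcome is then a fixed tree on which the strategy behaves exactly as it did during the construction.

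A \emph{gadget} of level $j$ has a start vertex and a weight $\omega\in[0,1]$, and lasts $RL^j$ rounds. At its end it names an unvisited \emph{exit} at least $L^j$ edges below its start. The whole construction is one gadget of level $m$ and weight $1$ that starts at the root.

A gadget of level $0$ is called a \emph{slot}. It attaches a star of $g=\lfloor k\omega/R\rfloor+1$ new leaves to its start vertex. Whenever the last unvisited leaves of its newest star are entered, it attaches a new star of $g$ leaves to one of them. Its exit is an unvisited leaf of its newest star.

A gadget of level $j\ge1$ runs two \emph{branches} from its start vertex in parallel. Each branch is a sequence of $L$ gadgets of level $j-1$, each starting at the exit of the previous one. This divides the duration into $L$ \emph{periods}. In period $i$, the gadget of branch $s\in\{1,2\}$ has weight $\omega q_{i,s}$, where $q_{i,1}+q_{i,2}=1$.

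Let $\sigma=1/(4p)$. The value $q_{i,1}$ starts at $1/2$ and changes only after the $p^2$ periods $R+p,R+2p,\dots,2R$. Each time it takes a step of $\pm\sigma$ according to a fair coin, unless it has reached $0$ or $1$. At the end, the exit of branch $s$ becomes the exit of the gadget with probability $q_{L,s}$. Different gadgets use independent randomness.

For a gadget $\Gamma$, let $N(\Gamma)$ be the number of agents that end a round on a vertex created by $\Gamma$, averaged over the rounds of $\Gamma$. Put $H(\Gamma)=\sqrt{N(\Gamma)}$ for a slot. For a gadget with subgadgets $\Gamma_{i,s}$, put
\[ H(\Gamma)=\frac1L\sum_{i,s}\sqrt{q_{i,s}}\,H(\Gamma_{i,s}). \]
Let $\EE_\Gamma$ denote expectation conditioned on the walks $q$ of all gadgets that strictly contain $\Gamma$. Let $\delta=1/(20000p^2)$.

\begin{claim}\label{cl:affinity}
Every gadget $\Gamma$ of level $j$ satisfies $\EE_\Gamma H(\Gamma)\le(1-\delta)^j\sqrt{\EE_\Gamma N(\Gamma)}$.
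\end{claim}

\begin{proof}
For $j=0$ this is Jensen's inequality. For $j\ge1$, condition also on the walk of $\Gamma$. Let $B$ and $b_{i,s}$ be the resulting conditional expectations of $N(\Gamma)$ and $N(\Gamma_{i,s})$. By induction, the conditional expectation of $H(\Gamma)$ is at most $(1-\delta)^{j-1}A$, where
\[ A=\frac1L\sum_{i,s}\sqrt{q_{i,s}b_{i,s}}. \]

For $i\ge R$, the vertices created by $\Gamma_{i+1,s}$ lie more than $RL^{j-1}$ edges below the start of $\Gamma$. A period lasts $RL^{j-1}$ rounds. So an agent on such a vertex was already in branch $s$ one period earlier. The expected average number of agents in branch $s$ during period $i$ is therefore at least $\max\{b_{i,s},b_{i+1,s}\}$. This gives
\[ LB\ge\sum_{i,s}b_{i,s}+\sum_{s}\sum_{R\le i<L}(b_{i+1,s}-b_{i,s})^+. \]
We bound $A$ in terms of $\sqrt B$. If $B=0$ then $A=0$, and otherwise we may scale the $b_{i,s}$ so that $B=1$. Since $\sum_{i,s}q_{i,s}=L$, we obtain
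\begin{equation}\label{eq:loss}
2L(1-A)\ge\sum_{i,s}\big(\sqrt{q_{i,s}}-\sqrt{b_{i,s}}\big)^2+\sum_s\sum_{R\le i<L}(b_{i+1,s}-b_{i,s})^+.
\end{equation}

Consider a step of the walk, and the branch whose share rises from $q$ to $q+\sigma$. At least one of the following holds in this branch:
\begin{itemize}
\item $b\ge q+\sigma/3$ in all $p$ periods before the step;
\item $b\le q+2\sigma/3$ in all $p$ periods after the step;
\item $b$ rises by at least $\sigma/3$ within these $2p$ periods.
\end{itemize}
In each case these periods contribute at least $\min\{p(\sigma/6)^2,\sigma/3\}=1/(576p)$ to the right-hand side of \eqref{eq:loss}. Each term is counted for at most two steps.

Hence $A\le\sqrt B$ always, and $A\le(1-\gamma)\sqrt B$ with $\gamma=1/(6912p^2)$ if the walk takes all $p^2$ steps. The final value of the walk has variance at most $p^2\sigma^2=1/16$, so the walk reaches $0$ or $1$ with probability at most $1/4$. By Cauchy--Schwarz,
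\[ \EE_\Gamma A\le\sqrt{1-3\gamma/4}\,\sqrt{\EE_\Gamma B}\le(1-\delta)\sqrt{\EE_\Gamma N(\Gamma)}.\qedhere \]
\end{proof}

\begin{claim}\label{cl:exit}
The final exit has expected depth at most $2L^m$.
\end{claim}

\begin{proof}
Let $P_z$ be the number of stars of a slot $z$ that are completely visited during the slot. The exit of $z$ lies $1+P_z$ edges below its start. We have $P_z\le R$ and $gP_z\le RN(z)$. With $g\ge k\omega_z/R$ this gives
\[ \omega_zP_z\le R^{3/2}\sqrt{\omega_zN(z)/k}. \]

The path to the final exit runs through $L^m$ slots. A slot $z$ is among them exactly if every gadget strictly containing it selects the branch of $z$. The walks are martingales, and their future steps are independent of the past. So, given the history up to the last round of $z$, this event has probability $\omega_z$.

For the top gadget $\Gamma$ we have $\sum_z\sqrt{\omega_zN(z)}=L^mH(\Gamma)$ and $N(\Gamma)\le k$. By Claim~\ref{cl:affinity}, the expected depth is
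\[ L^m+\EE\sum_z\omega_zP_z\le L^m\big(1+R^{3/2}(1-\delta)^m\big)\le2L^m, \]
where we used $\delta m\ge5\ln p$.
\end{proof}

By Claim~\ref{cl:exit}, in some outcome the final exit is not deleted. It is then an unvisited vertex after $RL^m$ rounds.

It remains to count the vertices. A slot creates at most $(R+1)g\le2(k\omega+R)$ of them. At any time there are $2^m$ slots, of total weight $1$. So the tree has at most $1+2L^m(k+R2^m)\le5kL^m$ vertices.
\end{proof}

\section{Consequences for competitiveness}

We now derive the theorems from the three lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Run the simulation of Lemma~\ref{lem:unfold} with the explorer of Lemma~\ref{lem:explorer}. If $G$ is not explored after $t$ rounds, then Lemma~\ref{lem:explorer} applies with $N=\OO(n\log k)$ and $d=3D$. Hence $t=\OO(\frac nk\log k+D\log^{3/2}k)$.
\end{proof}

If $G$ is known to be a tree, the unfolding is unnecessary: a probe is accepted whenever the vertex has an unvisited child. Lemma~\ref{lem:explorer} then gives $\OO(n/k+D\log^{3/2}k)$ rounds.

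\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $m=\lfloor\frac12\log k\rfloor$, and let $p$ be the largest integer with $10^5p^2\ln p\le m$. For large $k$ we have $p\ge2$ and $p^32^m\le k$, and $p^3=\Theta((\log k/\log\log k)^{3/2})$. The tree of Lemma~\ref{lem:lower} has $n/k+D\le7L^m$ and requires more than $p^3L^m$ rounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ports}]
Let $G'$ arise from $G$ by subdividing each edge $e=uv$ with two vertices $(u,e)$ and $(v,e)$, each named by its endpoint and port number. Then $G'$ has $\OO(m)$ vertices and radius at most $3D+1$.

We simulate the strategy of Theorem~\ref{thm:upper} on $G'$, where an agent at $(u,e)$ physically stands at $u$. When it enters $(u,e)$ from $u$, it crosses $e$ and returns, and so learns the name of $(v,e)$. When it moves from $(u,e)$ to $(v,e)$, it crosses $e$ once. Each simulated round takes at most two rounds. Once $G'$ is explored, every edge of $G$ has been traversed.
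\end{proof}

\section{Conclusions}

The optimal competitive ratio of deterministic collaborative exploration is $(\log k)^{3/2+o(1)}$, and cycles do not change this exponent. On trees, the result also separates synchronous from asynchronous exploration, where the additive term $D\log^2k$ per agent is necessary~\cite{CM25}.

Our bounds still differ by a factor of $(\log\log k)^{3/2}$, and we do not know whether the factor $\log k$ in the first term of Theorem~\ref{thm:upper} is needed. The strategy relies on global communication. The lower bound adapts the tree to the agents, so as it stands it does not cover randomized strategies.

\end{document}
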